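\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[margin=1.15in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\Sn}{{\mathbb S^n}}
\newcommand{\Sm}{{\mathbb S^m}}
\newcommand{\bS}{\mathbf{S}}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\e}{\varepsilon}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Div}{\operatorname{div}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\Rm}{\operatorname{Rm}}

\begin{document}

\title{On Saint-Venant compatibility and scalar curvature rigidity in the open hemisphere}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Min-Oo's conjecture on the scalar curvature rigidity of the hemisphere is false, even
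near the round metric. Brendle and Marques showed that its local form holds for geodesic
balls up to a certain radius, leaving the optimal radius undetermined. We prove that the
optimal radius is $\pi/2$ in every dimension $n\ge3$. In fact, every compact domain in an
open hemisphere is locally rigid, with no convexity assumption, and the metric need only
be close to the round one in $C^0$. Domains that lie in no closed hemisphere are not
locally rigid. The main tool is a representation of the solutions of the linearized
constraint by potentials, obtained from Saint-Venant compatibility and a choice of gauge.
In terms of these potentials the second variation is a sum of squares up to the equator.
\end{abstract}

\section{Introduction}

Let $(\Sn,g_0)$ be the unit sphere of dimension $n\ge3$, whose scalar curvature is
$R_0=n(n-1)$, and let $\Omega\subset\Sn$ be a compact, connected domain with smooth
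boundary. We study the metrics $g$ on $\Omega$ that satisfy
\begin{equation}\label{eq:main}
R_g\ge R_0\ \text{ in }\Omega,\qquad
g|_{T\partial\Omega}=g_0|_{T\partial\Omega},\qquad
H_g\ge H_{g_0}\ \text{ on }\partial\Omega,
\end{equation}
where $H$ is the mean curvature with respect to the outward normal (positive for small
balls). The domain is \emph{locally rigid} if every such metric close enough to $g_0$ has
constant sectional curvature $1$. Three questions arise:
\begin{enumerate}[itemsep=0pt,label=(\alph*)]
\item {\bfseries The optimal radius}: For which $\delta$ is the geodesic ball of radius
$\delta$ locally rigid?
\item {\bfseries General domains}: What is required of the shape of $\Omega$?
\item {\bfseries The notion of closeness}: How many derivatives of $g-g_0$ have to be small?
\end{enumerate}

For Euclidean balls, the analog of \eqref{eq:main} is rigid by the positive mass theorem
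\cite{Mia02,ST02}. Min-Oo conjectured a corresponding statement for the hemisphere (see
\cite{BMN11}). Hang and Wang proved it for conformal metrics \cite{HW06} and under a lower
bound on the Ricci curvature \cite{HW09}, but Brendle, Marques and Neves \cite{BMN11}
found counterexamples arbitrarily close to $g_0$. Brendle and Marques \cite{BM11} then
proved that the ball of radius $\delta$ is locally rigid in $W^{2,p}$, $p>n$, provided that
\[
\cos\delta\ge\frac{2}{\sqrt{n+3}}.
\]
Cox, Miao and Tam \cite{CMT13} enlarged this radius, still leaving a gap below $\pi/2$ in
every dimension. Miao and Tam \cite{MT12} treated balls close to the hemisphere under an
additional volume constraint, as well as certain convex domains. Qing and Yuan \cite{QY16}
treated small domains in static spaces. To our knowledge, question (a) has remained open.

\paragraph{Rigidity}
Our main result addresses all three questions (Theorem~\ref{thm:domain}):
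\begin{quote}
Let $\Omega$ be contained in an open hemisphere. There exists an $\e>0$ such that every
smooth metric satisfying \eqref{eq:main} and $\|g-g_0\|_{C^0(\Omega)}\le\e$ has constant
sectional curvature $1$. If $\partial\Omega$ is connected, then $g$ is the pullback of
$g_0$ by a diffeomorphism of $\Omega$ fixing the boundary.
\end{quote}
It is deduced from a statement about continuous metrics on the whole sphere
(Theorem~\ref{thm:C0}).

\paragraph{Sharpness}
A domain contained in no closed hemisphere is not locally rigid, even in $C^\infty$
(Proposition~\ref{prop:sharp}). Together with \cite{BMN11}, this settles question (a):
\begin{quote}
A geodesic ball in $\Sn$ is locally rigid if and only if its radius is less than $\pi/2$.
\end{quote}
We do not decide the remaining borderline domains, which lie in a closed hemisphere but in
no open one. The constant $\e$ is not explicit. Some closeness assumption is necessary for
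radii near $\pi/2$, since \cite{BMN11} contains counterexamples that are round near the
equator.

\paragraph{Compatibility and potentials}
As in \cite{FM75,BM11}, the problem is governed by a quadratic form $\E$, the second
variation of a weighted integral of the scalar curvature. In \cite{BM11,CMT13} this form is
estimated on divergence-free tensors, where boundary terms of indefinite sign restrict the
radius.

We use instead potentials, together with a compatibility theorem from the work of
Kupferman and Leder \cite{KL21} on elasticity in
manifolds of constant curvature. There, strains are recognized as Lie derivatives of the
metric by means of the Saint-Venant operator, equilibrated stresses are represented by
potentials, and the gauge freedom is spent on simplifying the equations and the boundary
conditions of the potentials. In our setting the role of the equilibrium equation is
played by the linearized scalar curvature constraint. Saint-Venant compatibility removes
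the deformation outside a ball, and with it all boundary terms. The remaining gauge freedom
allows us to solve the constraint by potentials, and to prove (Theorem~\ref{thm:positive}):
\begin{quote}
Let $h$ solve the linearized constraint on $\Sn$, and let its incompatibility be compactly
supported in the open hemisphere. Then $\E(h)\ge0$, and $\E(h)=0$ only if $h$ is compatible.
\end{quote}

Several other ingredients are borrowed. The gauge is a linearization of Bartnik's
quasi-spherical gauge \cite{Bar93}, and the identity from which $\E$ is computed is modeled
on Geroch's monotonicity formula \cite{Ger73}. The potentials are of the same kind as the
master variables of gravitational perturbation theory \cite{Mon74,KI03}, where forms such
as $\E$ are known as canonical energies \cite{HW13}. Ricci flow was used to treat scalar
curvature bounds for rough metrics in \cite{Sim02,MS12,Bam16,Bur19}. Here the flow destroys
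the boundary conditions, and we compensate for this by a stability estimate and a
continuity argument that runs backward in time.

\paragraph{The structure of this paper}
Section~2 introduces the Saint-Venant operator and the form $\E$. In Section~3 we construct
the potentials and prove that $\E$ is positive. In Section~4 we derive a nonlinear
stability estimate. In Section~5 we prove the rigidity theorems and their sharpness.

\section{Symmetric tensors on the sphere}

Fix a pole $o\in\Sn$. Let $\rho$ be the distance from $o$, let $B_\delta=\{\rho<\delta\}$,
and set
\[
f=\cos\rho,\qquad\text{so that}\qquad \nabla^2f=-fg_0 .
\]
Derivatives, norms and integrals refer to $g_0$ unless stated otherwise, and
$\Delta=\tr\nabla^2$.

\subsection{The Saint-Venant operator}

Let $\K(g)=\Rm_g-\frac12 g\wedge g$, with conventions such that $\K(g)=0$ exactly when $g$
has constant sectional curvature $1$. For a symmetric $2$-tensor $h$, define
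\[
\bS h=\frac{d}{dt}\Big|_0\K(g_0+th),\qquad
\bR h=\frac{d}{dt}\Big|_0R_{g_0+th}=\Div\Div h-\Delta\tr h-(n-1)\tr h .
\]
Up to a constant factor, $\bS$ is the Saint-Venant operator $\mathbf H_g$ of \cite{KL21}.
We call $\bS h$ the incompatibility of $h$. Both $\bS$ and $\bR$ annihilate every Lie
derivative $\Lie_Xg_0$. We use the following converse.

\begin{theorem}[{\cite{Cal61}, \cite[Sec.~4]{KL21}}]\label{thm:SV}
Let $M$ be either $\Sn$ or a closed geodesic ball in $\Sn$. If $h$ is smooth and $\bS h=0$
on $M$, then $h=\Lie_Xg_0$ for a smooth vector field $X$ on $M$.
\end{theorem}

A tensor $h\in W^{1,2}(\Sn)$ can be mollified by averaging its pullbacks under rotations
against a smooth approximate identity on $SO(n+1)$. The mollifications are smooth and
converge to $h$ in $W^{1,2}$. Mollification commutes with $\bS$, $\bR$ and $\Div$, and
enlarges supports by an arbitrarily small amount.

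\subsection{The second variation}

For $h$ small in $C^2$ we have the pointwise expansions
\begin{gather}
|\K(g_0+h)-\bS h|+|R_{g_0+h}-R_0-\bR h|\le C\|h\|_{C^2}\,(|h|+|\nabla h|),
\label{eq:first}\\
|R_{g_0+h}-R_0-\bR h-Q(h)|\le C\|h\|_{C^2}\,(|h|^2+|\nabla h|^2).
\label{eq:second}
\end{gather}
Here, up to a quadratic form in the undifferentiated $h$ (see \cite{FM75,BM11}),
\[
\begin{split}
Q(h)={}&\langle h,\Delta h+\nabla^2\tr h-2\nabla\Div h\rangle+\tfrac34|\nabla h|^2
-\tfrac12\nabla_kh_{ij}\nabla_ih_{jk}\\
&-|\Div h|^2+\langle\Div h,\nabla\tr h\rangle-\tfrac14|\nabla\tr h|^2 .
\end{split}
\]
The formal adjoint of $\bR$ is $\bR^*u=\nabla^2u-(\Delta u)g_0-(n-1)ug_0$. It annihilates
$f$, hence
\begin{equation}\label{eq:static}
\int_\Sn f\,\bR h=0\qquad\text{for every }h .
\end{equation}
We define the \emph{energy}
\[
\E(h)=-\int_\Sn f\,Q(h).
\]
After an integration by parts, $\E$ extends to a bounded quadratic form on $W^{1,2}(\Sn)$.
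If $\Div h=0$, then further integrations by parts give
\begin{equation}\label{eq:garding}
\E(h)=\frac14\int_\Sn f\,\big(|\nabla h|^2+|\nabla\tr h|^2\big)+\E_1(h),
\end{equation}
where $\E_1$ is an integral of terms of the types $h*\nabla h$ and $h*h$ with smooth
coefficients. In particular, $\E_1$ is continuous under weak convergence in $W^{1,2}$.
Note that the weight $f$ changes sign at the equator.

\begin{lemma}\label{lem:invariance}
If $h\in W^{1,2}$ satisfies $\bR h=0$ and $X\in W^{2,2}$, then $\E(h+\Lie_Xg_0)=\E(h)$.
\end{lemma}

\begin{proof}
By mollification we may assume that $h$ and $X$ are smooth. Let $\varphi_s$ be the flow of
$X$. Comparing the coefficients of $st$ in
$R_{\varphi_s^*(g_0+th)}=R_{g_0+th}\circ\varphi_s$, and polarizing $Q$, we obtain
\[
2Q(h,\Lie_Xg_0)+\bR(\Lie_Xh)=X(\bR h)=0 .
\]
By \eqref{eq:static}, $\Lie_Xg_0$ is $\E$-orthogonal to the kernel of $\bR$. Both $h$ and
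$\Lie_Xg_0$ belong to this kernel.
\end{proof}

\section{Potentials for the linearized constraint}

Set $m=n-1\ge2$ and let $\sigma$ be the unit round metric on $\Sm$. On the open hemisphere
we use the coordinates $r=\sin\rho\in[0,1)$ and $y\in\Sm$, in which
\[
g_0=f^{-2}dr^2+r^2\sigma,\qquad f^2=1-r^2,\qquad f\,d\mathrm{Vol}_{g_0}=r^m\,dr\,d\sigma .
\]
We call a tensor \emph{regular} if it vanishes outside some $B_\delta$, $\delta<\pi/2$, and
its components in the frames $(f\partial_r,r^{-1}e_A)$ are smooth on $[0,1)\times\Sm$,
where $(e_A)$ is any local orthonormal frame of $\sigma$. The $j$-th covariant derivative
of a regular tensor is $O(r^{-j})$. Since $n\ge3$, regular tensors belong to $W^{1,2}$.

In Sections~\ref{sec:gauge} and~\ref{sec:energy}, $h$ is a smooth symmetric tensor on $\Sn$
satisfying
\begin{equation}\label{eq:class}
\bR h=0\ \text{ on }\Sn,\qquad \bS h=0\ \text{ on }\Sn\setminus B_\delta,
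\qquad\text{for some }\delta<\pi/2 .
\end{equation}

\subsection{Choice of gauge}\label{sec:gauge}

\begin{lemma}\label{lem:gauge}
There exists a vector field $X\in W^{2,2}(\Sn)$, smooth away from $o$, such that
$h'=h-\Lie_Xg_0$ is regular and has the form
\begin{equation}\label{eq:gauge}
h'=2\nu f^{-2}dr^2+r^2(\beta^\flat\otimes dr+dr\otimes\beta^\flat)+r^2k .
\end{equation}
Here $\nu$, $\beta$ and $k$ are an $r$-dependent function, vector field and symmetric
tensor on $\Sm$, with $\beta^\flat=\sigma(\beta,\cdot)$, $\tr_\sigma k=0$ and
$\Div_\sigma k=0$.
\end{lemma}

\begin{proof}
By Theorem~\ref{thm:SV}, $h$ is a Lie derivative of $g_0$ on the closed ball
$\Sn\setminus B_\delta$. Extending the vector field smoothly to $\Sn$ and subtracting, we
may assume that $h$ vanishes outside $B_\delta$. Then $h$ is regular.

Write the restriction of $h$ to the level sets of $r$ as $r^2\kappa(r)$. The standard
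decomposition of symmetric tensors on a closed manifold \cite[Lemma~4.57]{Bes87} gives
\[
\kappa=k+\Lie_Z\sigma+2\xi\sigma ,
\]
with $k$ trace-free and divergence-free. If $Z$ is taken orthogonal to the conformal
Killing fields of $\sigma$, then $k,Z,\xi$ depend linearly and continuously on $\kappa$,
hence smoothly on $r\in[0,1)$. Set $X=r\xi\,\partial_r+Z$. The tangential part of
$\Lie_Xg_0$ is $r^2(2\xi\sigma+\Lie_Z\sigma)$, which yields \eqref{eq:gauge}. Since $X/r$
is regular, $\Lie_Xg_0$ is regular and $X\in W^{2,2}$.
\end{proof}

Thus $\bR h'=0$, $\bS h'=\bS h$, and by Lemma~\ref{lem:invariance}, $\E(h')=\E(h)$.
Decompose $\beta=\nabla^\sigma\chi+\beta^\perp$, where $\chi$ has zero mean and
$\Div_\sigma\beta^\perp=0$, and define
\begin{equation}\label{eq:potential}
\psi=-\frac rm\Div_\sigma\beta,\qquad \eta=\psi-\nu,\qquad \omega=r^{m-1}f^2\eta .
\end{equation}
The functions $\psi$ and $\eta$ are smooth up to $r=0$. We refer to $\omega$, $\beta^\perp$
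and $k$ as the \emph{potentials} of $h$. Let $(Y_a)$ be an orthonormal basis of spherical
harmonics, with $-\Delta_\sigma Y_a=\lambda_aY_a$. Each $\lambda_a$ is either $0$, or $m$,
or greater than $m$. A subscript $a$ denotes the coefficient of $Y_a$, and a prime on such
a coefficient denotes $d/dr$. Note that
\begin{equation}\label{eq:chi}
m\psi_a=r\lambda_a\chi_a .
\end{equation}

To compute $\bR h'$ and $\E(h')$ we use the path of metrics
\[
g_t=N^2dr^2+r^2\sigma_t(dy+t\beta\,dr,\,dy+t\beta\,dr),\qquad
N=\frac{1+t\nu}{f},\qquad \sigma_t=\sigma e^{tk},
\]
whose velocity at $t=0$ is $h'$. Since $k$ is trace-free, $\sigma_t$ has the same volume
element as $\sigma$. The level sets of $r$ have second fundamental form
$A=\frac1{2N}(\partial_r-t\Lie_\beta)(r^2\sigma_t)$. Their mean curvature $H$ and the
trace-free part $A^\circ$ satisfy
\begin{gather}
H=\frac{m(1+t\psi)}{rN}=\frac{mf}{r}\big(1+t\eta+O(t^2)\big),\label{eq:H}\\
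|A^\circ|^2=\tfrac14t^2f^2\,\big|\partial_rk-(\Lie_\beta\sigma)^\circ\big|_\sigma^2+O(t^3).
\label{eq:A}
\end{gather}
The Gauss equation and the variation formula for the mean curvature give
\begin{equation}\label{eq:R}
R_{g_t}=\frac{R_{\sigma_t}}{r^2}-\frac{2\Delta_{\sigma_t}N}{r^2N}
-\frac2N(\partial_r-t\beta)H-\frac{m+1}{m}H^2-|A^\circ|^2 .
\end{equation}
Moreover, since $k$ is trace-free and divergence-free \cite[Thm.~4.60]{Bes87},
\begin{equation}\label{eq:TT}
\begin{gathered}
R_{\sigma_t}=m(m-1)+O(t^2),\\
\int_\Sm R_{\sigma_t}=m(m-1)|\Sm|-\frac{t^2}4\int_\Sm\big(|\nabla^\sigma k|^2+2|k|^2\big)+O(t^3).
\end{gathered}
\end{equation}
(For $m=2$ one has $k=0$.) Integrals over $\Sm$, and the norms inside them, refer to
$\sigma$.

The next lemma shows that the constraint is solved by the potential $\omega$.

\begin{lemma}\label{lem:constraint}
For every $a$,
\begin{equation}\label{eq:constraint}
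(\lambda_a-m)\psi_a=\lambda_a\eta_a+m\,r^{2-m}\omega_a' .
\end{equation}
If $\lambda_a\in\{0,m\}$, then $\omega_a=\eta_a=0$.
\end{lemma}

\begin{proof}
We differentiate \eqref{eq:R} at $t=0$, using \eqref{eq:H}, \eqref{eq:TT}, $\nu=\psi-\eta$
and $(mf/r)'=-m/(r^2f)$. This gives
\[
\tfrac12r^2\,\bR h'=-\Delta_\sigma(\psi-\eta)+m(2\eta-\psi)-mrf^2\partial_r\eta-m(m+1)f^2\eta .
\]
By \eqref{eq:potential},
$r^{2-m}\partial_r\omega=rf^2\partial_r\eta+((m+1)f^2-2)\eta$. Hence
\[
\tfrac12r^2\,\bR h'=-(\Delta_\sigma+m)\psi+\Delta_\sigma\eta-m\,r^{2-m}\partial_r\omega,
\]
and \eqref{eq:constraint} follows. If $\lambda_a=m$, the left-hand side of
\eqref{eq:constraint} vanishes. If $\lambda_a=0$, it vanishes by \eqref{eq:chi}. In both
cases $\omega_a$ solves a homogeneous linear first-order equation on $(0,1)$ and vanishes
near $r=1$, so it vanishes identically.
\end{proof}

\subsection{The energy in terms of the potentials}\label{sec:energy}

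\begin{proposition}\label{prop:energy}
If $h$ is smooth and satisfies \eqref{eq:class}, then
\begin{equation}\label{eq:energy}
\begin{split}
\E(h)={}&\frac14\int_0^1\!\!\int_\Sm\Big[r^{m-2}\big(|\nabla^\sigma k|^2+2|k|^2\big)
+r^mf^2\big(|\partial_rk|^2+|\Lie_{\beta^\perp}\sigma|^2\big)\Big]\,d\sigma\,dr\\
&+\sum_{\lambda_a>m}\frac{m^3(m-1)}{\lambda_a(\lambda_a-m)}
\int_0^1\Big[r^{2-m}f^2(\omega_a')^2+\lambda_ar^{-m}\omega_a^2\Big]\,dr .
\end{split}
\end{equation}
\end{proposition}

\begin{proof}
We multiply \eqref{eq:R} by $r^m(1+t\psi)$ and integrate over $\Sm$. By \eqref{eq:H},
$(1+t\psi)/N=rH/m$, and by \eqref{eq:potential},
$\int_\Sm\beta(H^2)=\frac mr\int_\Sm H^2\psi$. The third and fourth terms of \eqref{eq:R}
therefore contribute
\[
-\frac{r^{m+1}}m\,\partial_r\!\int_\Sm H^2+tr^m\!\int_\Sm H^2\psi
-\frac{m+1}m\,r^m\!\int_\Sm H^2(1+t\psi).
\]
Collecting terms, and using $\int_\Sm\psi=0$, we obtain the exact identity
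\begin{equation}\label{eq:exact}
\begin{split}
r^m\!\int_\Sm&(R_{g_t}-R_0)(1+t\psi)
=r^{m-2}\!\int_\Sm R_{\sigma_t}(1+t\psi)-R_0r^m|\Sm|
-\frac{2r^{m-1}}m\int_\Sm H\Delta_{\sigma_t}N\\
&-\frac1m\,\partial_r\Big(r^{m+1}\!\int_\Sm H^2\Big)
-\frac{tr^m}m\int_\Sm H^2\psi-r^m\!\int_\Sm(1+t\psi)|A^\circ|^2 .
\end{split}
\end{equation}

We extract the coefficient of $t^2$ and integrate it over $r\in(0,1)$. Write
$g_t=g_0+th'+t^2h''+O(t^3)$, where $h''$ is regular. Since $\bR h'=0$, the left-hand side
gives
\[
\int_\Sn f\,\big(Q(h')+\bR h''\big)=-\E(h').
\]
Here the integrations by parts are justified because their boundary terms on small spheres
about $o$ are $O(r^{m-1})$. The total derivative on the right-hand side of \eqref{eq:exact}
contributes nothing for the same reason. For the remaining terms we use \eqref{eq:H},
\eqref{eq:A} and \eqref{eq:TT}. The result is
\begin{equation}\label{eq:E1}
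\begin{split}
\E(h)=\int_0^1\!\!\int_\Sm\Big[&\tfrac14r^{m-2}\big(|\nabla^\sigma k|^2+2|k|^2\big)
+2r^{m-2}\langle\nabla^\sigma\eta,\nabla^\sigma(\eta-\psi)\rangle\\
&+2mr^{m-2}f^2\eta\psi
+\tfrac14r^mf^2\big|\partial_rk-(\Lie_\beta\sigma)^\circ\big|^2\Big]\,d\sigma\,dr .
\end{split}
\end{equation}

We have $(\Lie_\beta\sigma)^\circ=\Lie_{\beta^\perp}\sigma+2((\nabla^\sigma)^2\chi)^\circ$.
These two tensors and $\partial_rk$ are mutually orthogonal in $L^2(\Sm)$, because
$\partial_rk$ is trace-free and divergence-free, and the divergence of
$((\nabla^\sigma)^2\chi)^\circ$ is a gradient. By Bochner's formula and \eqref{eq:chi},
\[
\int_\Sm\big|((\nabla^\sigma)^2\chi)^\circ\big|^2
=\frac{m-1}m\sum_a\lambda_a(\lambda_a-m)\chi_a^2
=\frac{m(m-1)}{r^2}\sum_{\lambda_a>m}\frac{\lambda_a-m}{\lambda_a}\,\psi_a^2 .
\]
The terms of \eqref{eq:E1} involving $k$ and $\beta^\perp$ thus form the first line of
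\eqref{eq:energy}. By Lemma~\ref{lem:constraint}, the modes with $\lambda_a\le m$ contribute
nothing to the other terms. Fix a mode with $\lambda_a>m$, omit the index $a$, and set
$\mu=\lambda-m$. Its contribution is $\int_0^1 e\,dr$, where
\[
e=r^{m-2}\Big[2\lambda\eta^2-2(\lambda-mf^2)\eta\psi+\frac{m(m-1)\mu}{\lambda}f^2\psi^2\Big].
\]
We substitute $\psi=(\lambda\eta+mr^{2-m}\omega')/\mu$ and $\eta=r^{1-m}f^{-2}\omega$, and
use $\lambda-mf^2=\mu+mr^2$:
\[
e=\frac{m^3(m-1)}{\lambda\mu}\,r^{2-m}f^2(\omega')^2
+\frac m\mu\Big[\lambda\,\frac{(m-1)f^2-2r^2}{r^mf^4}\,\omega^2+2G\omega\omega'\Big],
\qquad G=\frac{m^2-\lambda f^{-2}}{r^{m-1}} .
\]
Now
\[
G'=\lambda\,\frac{(m-1)f^2-2r^2}{r^mf^4}-\frac{m^2(m-1)}{r^m},
\]
so the square bracket equals $(G\omega^2)'+m^2(m-1)r^{-m}\omega^2$. The function
$G\omega^2$ vanishes near $r=1$ and is $O(r^{m-1})$ as $r\to0$. Integrating, we obtain the
second line of \eqref{eq:energy}.
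\end{proof}

\subsection{Positivity}

\begin{theorem}\label{thm:positive}
Let $u\in W^{1,2}(\Sn)$ satisfy $\bR u=0$, and suppose that $\bS u$ is supported in
$\overline{B_\delta}$ for some $\delta<\pi/2$. Then $\E(u)\ge0$. If $\E(u)=0$, then
$\bS u=0$, and if in addition $\Div u=0$, then $u=0$.
\end{theorem}

\begin{proof}
The mollifications $h_j$ of $u$ satisfy \eqref{eq:class} with a slightly larger radius,
and $\E(h_j)\to\E(u)$. By Proposition~\ref{prop:energy}, $\E(u)\ge0$.

Suppose that $\E(u)=0$, and let $U=\{0<\rho<\pi/2\}$. Split each tensor $h_j'$ of
Lemma~\ref{lem:gauge} as $p_j+q_j$. The part $p_j$ is formed by the Killing component of
$\beta^\perp$ and by the modes of $\chi$ and $\nu$ with $\lambda_a=m$.

We claim that $p_j$ is a Lie derivative of $g_0$ on $U$. A Killing component $\beta(r)$ is
produced by the vector field $-\int_r^1\beta(s)\,ds$. If $\lambda_a=m$, then
$(\nabla^\sigma)^2Y_a=-Y_a\sigma$. The Lie derivative of $g_0$ along
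$\zeta(r)(rY_a\partial_r+\nabla^\sigma Y_a)$ therefore has the form \eqref{eq:gauge}, with
$k=0$ and
\[
\beta=\Big(\zeta'+\frac{\zeta}{rf^2}\Big)\nabla^\sigma Y_a .
\]
Choose $\zeta$, vanishing near $r=1$, so that the coefficient equals $\chi_a$. The argument
of Lemma~\ref{lem:constraint} applies to this Lie derivative as well, so both tensors have
$\nu_a=\psi_a$. This proves the claim.

Next, $q_j\to0$ in the sense of distributions on $U$. Indeed, every term in
\eqref{eq:energy} tends to zero. Hence $k\to0$ in $L^2_{\mathrm{loc}}(U)$, and the same
holds for the non-Killing component of $\beta^\perp$, by Korn's inequality on $\Sm$.
Furthermore, $\omega$ and $\partial_r\omega$ tend to zero in
$L^2_{\mathrm{loc}}((0,1);W^{-2,2}(\Sm))$. By \eqref{eq:constraint}, \eqref{eq:chi} and
\eqref{eq:potential}, the parts of $\psi$, $\chi$ and $\nu$ with $\lambda_a>m$ tend to zero
as distributions. Their constant modes vanish.

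It follows that $\bS u=\lim\bS h_j=\lim\bS q_j=0$ on $U$. Thus $\bS u\in W^{-1,2}$ is
supported at the point $o$, which forces $\bS u=0$. Finally, if $\Div u=0$, then each $h_j$
is divergence-free and is a Lie derivative by Theorem~\ref{thm:SV}. It is therefore
$L^2$-orthogonal to itself, and $u=0$.
\end{proof}

\section{Stability}

We now turn Theorem~\ref{thm:positive} into a nonlinear estimate. It is important for the
sequel that the metric is not required to be exactly round outside the ball.

\begin{proposition}\label{prop:stability}
For every $\delta<\pi/2$ there exist $c,C>0$ with the following property. Let $g=g_0+h$ be
a metric on $\Sn$, and let $\tau\ge0$, with
\[
\Div h=0,\qquad\|h\|_{C^2}\le c,\qquad R_g\ge R_0,\qquad
|\K(g)|\le\tau\ \text{ on }\Sn\setminus B_\delta .
\]
Then $\|h\|_{W^{1,2}}^2\le C\tau$.
\end{proposition}

\begin{proof}
Otherwise there exist such $g_j=g_0+h_j$ and $\tau_j$, with $\|h_j\|_{C^2}\to0$,
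$\e_j=\|h_j\|_{W^{1,2}}>0$ and $\tau_j=o(\e_j^2)$. Passing to a subsequence,
$u_j=h_j/\e_j$ converges weakly in $W^{1,2}$, and strongly in $L^2$, to a divergence-free
tensor $u$.

On $B_\delta$ we have $f\ge\cos\delta>0$, and outside $B_\delta$ we have
$|R_{g_j}-R_0|\le C\tau_j$. By \eqref{eq:second} and \eqref{eq:static},
\[
\cos\delta\int_\Sn|R_{g_j}-R_0|-C\tau_j\le\int_\Sn f\,(R_{g_j}-R_0)
=-\e_j^2\,\E(u_j)+o(\e_j^2).
\]
Consequently,
\begin{equation}\label{eq:limsup}
\limsup\E(u_j)\le0\qquad\text{and}\qquad\|R_{g_j}-R_0\|_{L^1}=O(\e_j^2).
\end{equation}
Dividing \eqref{eq:first} by $\e_j$, we find that $\bR u=0$ on $\Sn$ and that $\bS u=0$
outside $\overline{B_\delta}$.

On divergence-free tensors, the linearization of $\Ric_g-(n-1)g$ is
$-\frac12(\Delta h+\nabla^2\tr h)$ plus terms of order zero. By \eqref{eq:first}, outside
$B_\delta$,
\[
|\Delta h_j+\nabla^2\tr h_j|\le C(\tau_j+|h_j|+|\nabla h_j|).
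\]
Taking the trace gives the same bound for $\Delta\tr h_j$. Fix $\delta'\in(\delta,\pi/2)$.
Interior elliptic estimates, applied first to $\tr h_j$ and then to $h_j$, show that $u_j$
is bounded in $W^{2,2}(\Sn\setminus B_{\delta'})$. Hence $u_j\to u$ strongly in
$W^{1,2}(\Sn\setminus B_{\delta'})$.

Since $f>0$ on $B_{\delta'}$, it follows from \eqref{eq:garding} and \eqref{eq:limsup}
that $\E(u)\le\liminf\E(u_j)\le0$. By Theorem~\ref{thm:positive}, $u=0$. Using
\eqref{eq:garding} once more,
\[
\tfrac14\cos\delta'\int_{B_{\delta'}}|\nabla u_j|^2\le\E(u_j)+o(1).
\]
Thus $u_j\to0$ in $W^{1,2}(\Sn)$, contradicting $\|u_j\|_{W^{1,2}}=1$.
\end{proof}

We need a version of this estimate that is invariant under diffeomorphisms. For a smooth
metric $g$ on $\Sn$, set
\[
\Theta(g)=\sum_{i=0}^{n+10}\sup\big|(\nabla^g)^i\K(g)\big|_g .
\]

\begin{lemma}\label{lem:slice}
For every $c>0$ there exists a $\theta>0$ such that if $\Theta(g)\le\theta$ and $p\in\Sn$,
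then there is a $C^4$ diffeomorphism $\Phi$ with $\Phi(o)=p$ and
\[
\Phi^*g=g_0+h,\qquad\Div h=0,\qquad\|h\|_{C^3}\le c .
\]
\end{lemma}

\begin{proof}
Let $\Theta(g_j)\to0$. The theorems of Myers and Klingenberg bound the diameters from above
and the injectivity radii from below. By the Cheeger--Gromov compactness theorem (see
\cite{Pet16}), after passing to a subsequence and pulling back by diffeomorphisms, $g_j$
converges in $C^{n+10}$ to a metric of constant curvature $1$ on a simply-connected
manifold. We may take this metric to be $g_0$. By the slice theorem \cite{Ebi70}, a metric
close to $g_0$ in $W^{s,2}$, $s>n/2+4$, is the pullback of $g_0+h$ by a $W^{s+1,2}$
diffeomorphism, where $h$ is divergence-free and small in $W^{s,2}$. Composing with a
rotation, we arrange that $\Phi(o)=p$.
\end{proof}

\begin{corollary}\label{cor:stability}
For every $\delta<\pi/2$ there exist $\theta,C>0$ with the following property. If
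$\Theta(g)\le\theta$, $R_g\ge R_0$, and $|\K(g)|_g\le\tau$ outside some $g$-geodesic ball
of radius $\delta$, then
\[
\int_\Sn|\K(g)|_g^2\,d\mathrm{Vol}_g\le C\tau^{1/2}.
\]
\end{corollary}

\begin{proof}
Fix $\delta'\in(\delta,\pi/2)$ and apply Lemma~\ref{lem:slice}, with $p$ the center of the
ball. If $c$ is small, the ball is contained in $\Phi(B_{\delta'})$, and
Proposition~\ref{prop:stability} gives $\|h\|_{W^{1,2}}\le C\tau^{1/2}$. By
\eqref{eq:first} and interpolation,
\[
\|\K(g_0+h)\|_{L^2}^2\le C\|h\|_{W^{2,2}}^2\le C\|h\|_{W^{1,2}}\|h\|_{W^{3,2}}
\le C\tau^{1/2}.\qedhere
\]
\end{proof}

\section{Rigidity}

\subsection{Continuous metrics}

Following \cite{Gro14,Bur19}, we say that a continuous metric $g$ on $\Sn$ satisfies
$R_g\ge R_0$ \emph{in the weak sense} if it is a uniform limit of smooth metrics $g_i$ with
$R_{g_i}\ge R_0-o(1)$.

We regularize such metrics by the normalized Ricci--DeTurck flow with background $g_0$,
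\begin{equation}\label{eq:flow}
\partial_tg=-2\Ric_g+2(n-1)g+\Lie_Vg,\qquad
V^k=g^{ij}\big(\Gamma(g)_{ij}^k-\Gamma(g_0)_{ij}^k\big).
\end{equation}
This is a rescaling of the Ricci--DeTurck flow whose background is the shrinking sphere,
and $g_0$ is a stationary solution. We use the following result, stated for this
normalization.

\begin{theorem}[{\cite{Sim02,KoL12}, \cite[Sec.~3]{Bur19}}]\label{thm:flow}
There exist $\e_1,T\in(0,1)$ and constants $C_i$, depending only on $n$, such that every
continuous metric $g$ with $\|g-g_0\|_{C^0}<\e_1$ is the initial value of a solution $g(t)$
of \eqref{eq:flow}, continuous for $t\in[0,T]$ and smooth for $t>0$, satisfying
\begin{equation}\label{eq:smoothing}
|\nabla^i(g(t)-g_0)|\le C_i\,t^{-i/2}\|g-g_0\|_{C^0},\qquad i\ge0 .
\end{equation}
Smooth initial data give the classical solution. If the initial data converge uniformly,
then the solutions converge smoothly for every $t>0$.
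\end{theorem}

\begin{theorem}\label{thm:C0}
For every $n\ge3$ and $\delta<\pi/2$ there exists an $\e>0$ with the following property.
Let $g$ be a continuous metric on $\Sn$ such that
\[
\|g-g_0\|_{C^0}\le\e,\qquad g=g_0\ \text{ on }\Sn\setminus B_\delta,\qquad
R_g\ge R_0\ \text{ in the weak sense}.
\]
Then $(\Sn,g)$ is isometric to $(\Sn,g_0)$ as a metric space.
\end{theorem}

\begin{proof}
Let $g(t)=g_0+h(t)$ be the flow of Theorem~\ref{thm:flow}, and fix
$\delta<\delta_1<\delta_2<\pi/2$. We write $O(t^\infty)$ for a quantity bounded by $C_lt^l$
for every $l$. All constants are independent of $g$ and of $\e$, once $\e$ is small.

\emph{Step 1: the scalar curvature.} Along a smooth solution of \eqref{eq:flow},
\[
\partial_tR=\Delta_{g(t)}R+V(R)+2|\Ric|^2-2(n-1)R
\ge\Delta_{g(t)}R+V(R)+\tfrac2nR(R-R_0).
\]
We apply the maximum principle to the flows starting from the approximations $g_i$ and
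pass to the limit. This gives $R_{g(t)}\ge R_0$ for all $t\in(0,T]$.

\emph{Step 2: the exterior remains almost round.} In terms of $h$, equation
\eqref{eq:flow} has the form
\[
\partial_th=g^{ij}\nabla_i\nabla_jh+O(|h|)+O(|\nabla h|^2).
\]
Since $|h|\le C_0\e$ is small, the term $O(|h||\nabla h|^2)$ in the evolution of $|h|^2$ is
absorbed by $-2g^{ij}\langle\nabla_ih,\nabla_jh\rangle$. Therefore
\[
\partial_t|h|^2\le g^{ij}\nabla_i\nabla_j|h|^2+C|h|^2 .
\]
Let $\phi$ be a smooth function with $\phi=0$ on $B_\delta$ and $\phi=1$ outside
$B_{\delta_1}$. There is a constant $C'$ such that for every $L\ge1$, the function
$\exp(-L\phi+C'L^2t)$ is a supersolution of this inequality. It dominates $|h|^2$ at $t=0$,
hence at all times. Choosing $L=t^{-1/2}$ at time $t$, we get
\[
|h(t)|^2\le Ce^{-1/\sqrt t}\qquad\text{on }\Sn\setminus B_{\delta_1}.
\]
Interpolation with \eqref{eq:smoothing} gives
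$\|h(t)\|_{C^2(\Sn\setminus B_{\delta_1})}=O(t^\infty)$. For small $\e$, the set
$B_{\delta_1}$ lies in the $g(t)$-geodesic ball of radius $\delta_2$ about $o$. Outside
that ball we thus have $|\K(g(t))|=O(t^\infty)$.

\emph{Step 3: continuation backward in time.} Let $\theta$ be the constant of
Corollary~\ref{cor:stability} for the radius $\delta_2$. At every time at which
$\Theta(g(t))\le\theta$, Steps~1 and~2 and the corollary give
$\|\K(g(t))\|_{L^2}=O(t^\infty)$. By \eqref{eq:smoothing}, every derivative of $g(t)$ and
of $\K(g(t))$ is bounded by a negative power of $t$. Interpolating, we obtain
\begin{equation}\label{eq:improve}
\Theta(g(t))\le\theta\quad\Longrightarrow\quad\Theta(g(t))\le C''t .
\end{equation}
Fix $t_0\le T$ with $C''t_0\le\theta/2$. By \eqref{eq:smoothing},
$\Theta(g(t_0))\le\theta$ if $\e$ is small enough. The set of $t\in(0,t_0]$ with
$\Theta(g(t))\le\theta$ is then nonempty. It is closed by continuity and open by
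\eqref{eq:improve}, so it is all of $(0,t_0]$. Hence $\Theta(g(t))\to0$ as $t\to0$.

By Lemma~\ref{lem:slice}, there exist diffeomorphisms from $(\Sn,g(t))$ to $(\Sn,g_0)$
whose bi-Lipschitz constants tend to $1$. Since $g(t)\to g$ uniformly, a subsequence of
these maps converges to an isometry from $(\Sn,g)$ onto $(\Sn,g_0)$.
\end{proof}

\subsection{Domains with boundary}

\begin{theorem}\label{thm:domain}
Let $n\ge3$ and let $\Omega\subset\Sn$ be a compact, connected domain with smooth boundary,
contained in an open hemisphere. There exists an $\e>0$ such that if a smooth metric $g$ on
$\Omega$ satisfies \eqref{eq:main} and $\|g-g_0\|_{C^0(\Omega)}\le\e$, then $(\Omega,g)$ is
isometric to a domain in $\Sn$ whose complementary components are congruent to those of
$\Omega$. If $\partial\Omega$ is connected, then $g=\Phi^*g_0$ for a diffeomorphism $\Phi$
of $\Omega$ that restricts to the identity on $\partial\Omega$.
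\end{theorem}

\begin{proof}
Choose $o$ and $\delta<\pi/2$ such that $\Omega\subset B_\delta$. Near $\partial\Omega$,
let $\Psi$ be the map taking the point with $g_0$-Fermi coordinates $(y,s)$ to the point
with $g$-Fermi coordinates $(y,s)$. The two unit normals differ by $O(\e)$. On a
sufficiently thin collar, whose width may depend on $g$, the map $\Psi$ therefore moves
points by $O(\e s)$, and its differential is within $O(\e)$ of the identity. Cutting off
across this collar extends $\Psi$ to a diffeomorphism of $\Omega$, which fixes the boundary
and satisfies $\|\Psi^*g-g_0\|_{C^0}\le C\e$, with $C$ independent of $g$.

Define $\hat g=\Psi^*g$ on $\Omega$ and $\hat g=g_0$ elsewhere. This metric is continuous
and piecewise smooth, with $R\ge R_0$ on both sides of $\partial\Omega$ and
$H_g\ge H_{g_0}$ along $\partial\Omega$. We verify that $R_{\hat g}\ge R_0$ in the weak
sense. By Miao's smoothing of corners \cite[Prop.~3.1]{Mia02}, there exist $C^2$ metrics
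$\hat g_i\to\hat g$ uniformly, which coincide with $\hat g$ outside collars shrinking to
$\partial\Omega$, and whose scalar curvatures are uniformly bounded below. We may thus
choose uniformly bounded smooth functions $q_i\ge(R_0-R_{\hat g_i})_+$ that tend to zero in
every $L^p$, $p<\infty$. Let $\bar q_i$ be the $\hat g_i$-mean of $q_i$, and let $v_i$ be
the solution of zero mean of
\[
-\frac{4(n-1)}{n-2}\,\Delta_{\hat g_i}v_i=q_i-\bar q_i .
\]
By the De Giorgi--Moser estimate, $v_i\to0$ uniformly. The scalar curvature of
$(1+v_i)^{4/(n-2)}\hat g_i$ is
\[
(1+v_i)^{-\frac{n+2}{n-2}}\big(q_i-\bar q_i+(1+v_i)R_{\hat g_i}\big)\ge R_0-o(1).
\]
These metrics converge uniformly to $\hat g$, and each can be approximated in $C^2$ by
smooth metrics. This proves the weak bound.

For small $\e$, Theorem~\ref{thm:C0} provides an isometry $I:(\Sn,\hat g)\to(\Sn,g_0)$. By
the Myers--Steenrod theorem, $I$ is a smooth Riemannian isometry away from
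$\partial\Omega$. On each component of $\Sn\setminus\Omega$ it is therefore the restriction
of an element of $O(n+1)$. In particular, $I(\Omega)$ is a smooth domain. Since $I$ maps
Fermi coordinates to Fermi coordinates, $I|_\Omega$ is smooth up to the boundary. If
$\partial\Omega$ is connected, then so is $\Sn\setminus\Omega$, and we may normalize $I$ to
be the identity there. Then $\Phi=I\circ\Psi^{-1}$ is the required diffeomorphism.
\end{proof}

\subsection{Sharpness}

The following is a duality argument of a familiar kind; compare \cite{FM75,HW06}.

\begin{proposition}\label{prop:sharp}
Let $\Omega\subset\Sn$ be a compact, connected domain with smooth nonempty boundary,
contained in no closed hemisphere. Then $g_0$ is a $C^\infty$-limit of metrics on $\Omega$
that satisfy \eqref{eq:main} with both inequalities strict.
\end{proposition}

\begin{proof}
Let $\dot H(h)$ denote the linearized mean curvature. It suffices to find a smooth $h$ with
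$h|_{T\partial\Omega}=0$, $\bR h>0$ on $\Omega$ and $\dot H(h)>0$ on $\partial\Omega$, for
then $g_0+th$ has the required properties for small $t>0$. If there is no such $h$, the
Hahn--Banach theorem provides nonnegative measures $\mu_1$ on $\Omega$ and $\mu_2$ on
$\partial\Omega$, not both zero, such that
\[
\int_\Omega\bR h\,d\mu_1+\int_{\partial\Omega}\dot H(h)\,d\mu_2=0
\qquad\text{whenever }h|_{T\partial\Omega}=0 .
\]
In the interior, $\bR^*\mu_1=0$. The trace of this equation is $(\Delta+n)\mu_1=0$, so
$\mu_1$ has a smooth density $\ell\ge0$ there, and $\nabla^2\ell=-\ell g_0$. Thus $\ell$ is
the restriction of a linear function on $\mathbb R^{n+1}$. By the assumption on $\Omega$,
$\ell=0$, so $\mu_1$ is supported on $\partial\Omega$.

Let $s$ be a smooth function equal to the distance from $\partial\Omega$ near the boundary.
For $h=s^2g_0$ we have $\bR h=-2(n-1)$ and $\dot H(h)=0$ on $\partial\Omega$, hence
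$\mu_1=0$. For $h=sg_0$ we have $\dot H(h)=-(n-1)/2$, hence $\mu_2=0$. This is a
contradiction.
\end{proof}

\begin{corollary}
Let $n\ge3$ and $0<\delta<\pi$. If $\delta<\pi/2$, then $\overline{B_\delta}$ is locally
rigid in the $C^0$ topology. If $\delta\ge\pi/2$, then it is not locally rigid even in the
$C^\infty$ topology.
\end{corollary}

\begin{proof}
The case $\delta<\pi/2$ is Theorem~\ref{thm:domain}, and the case $\delta>\pi/2$ is
Proposition~\ref{prop:sharp}. For $\delta=\pi/2$, the proof of \cite[Thm.~4]{BMN11}
constructs a smooth family of metrics issuing from $g_0$, which agree with $g_0$ on the
equator and satisfy $R>R_0$ and $H>0$ for small positive values of the parameter.
\end{proof}

\end{document}
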